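\documentclass[12pt]{article}

\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\spec}{\operatorname{spec}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Vinogradov's mean value theorem and Fourier decoupling\\ in small characteristic}
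\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-0.7in}

\begin{abstract}
We prove the main conjecture in Vinogradov's mean value theorem over $\F_q[T]$ for every degree and every characteristic. This extends a theorem of Wooley, in which the characteristic must exceed the degree.
\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $\I_N$ be the set of the $q^N$ polynomials in $\F_q[T]$ of degree less than $N$. Write $J_{s,k}(N)$ for the number of $\mathbf{x},\mathbf{y}\in\I_N^s$ with
\begin{equation}\label{system}
x_1^j+\cdots+x_s^j=y_1^j+\cdots+y_s^j\qquad(1\leq j\leq k).
\end{equation}
Our subject is the growth of $J_{s,k}(N)$ as $N\to\infty$, with $q,s,k$ fixed. Over $\Z$, the sharp exponent was found by Wooley \cite{Woo16} for $k=3$, and by Bourgain--Demeter--Guth \cite{BDG} and Wooley \cite{Woo19} in general. Wooley \cite[\S17]{Woo19} obtained the same exponent over $\F_q[T]$ when $p>k$.

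For $p\leq k$ the answer has a different form, since the equation of degree $pj$ is the $p$-th power of the equation of degree $j$. Only $r=k-\lfloor k/p\rfloor$ equations remain, and the sum of their degrees is
\begin{equation*}
\kappa=\sum_{1\leq j\leq k,\ p\nmid j}j.
\end{equation*}
The left-hand sides of \eqref{system} therefore take at most $q^{\kappa N}$ joint values. Cauchy--Schwarz and the diagonal solutions give
\begin{equation*}
J_{s,k}(N)\geq\max\big(q^{sN},\,q^{(2s-\kappa)N}\big).
\end{equation*}
The \emph{main conjecture} in this setting is that this bound is sharp up to a factor $q^{\eps N}$. The best earlier result known to us for $k>p$ is the one-variable case of the theorem of Kuo--Liu--Zhao \cite{KLZ}; see also the account of unpublished work of Liu--Wooley in \cite{Yam}. Taking $p\nmid k$, as one may, it gives the conjectured bound for $s\geq r(k+1)$. This threshold is at least twice the critical value $s=\kappa$.

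Our main theorem covers all $s$.

\begin{theorem}\label{mainthm}
For every prime power $q$, all $s,k\in\N$ and every $\eps>0$,
\begin{equation*}
J_{s,k}(N)\lesssim_{q,s,k,\eps}q^{\eps N}\big(q^{sN}+q^{(2s-\kappa)N}\big).
\end{equation*}
\end{theorem}

Mean values of this kind are a basic input to Waring's problem over function fields \cite{LW,Yam} and to the equidistribution theory of polynomial sequences in positive characteristic \cite{LLW}. Corollary \ref{hua} below is an example of the estimates used in the former.

The following notation is in force throughout:
\begin{itemize}
\item $1=j_1<j_2<\cdots$ are the positive integers prime to $p$, and $\kappa_r=j_1+\cdots+j_r$, with $\kappa_0=0$;
\item $\gamma_r(t)=(t^{j_1},\ldots,t^{j_r})$ is the \emph{reduced moment curve};
\item $\partial^{[j]}\psi(t)$ is the coefficient of $h^j$ in $\psi(t+h)$, and for a tuple $\varphi=(\varphi_1,\ldots,\varphi_r)$ of polynomials,
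\begin{equation*}
\cW_\varphi=\det\big(\partial^{[j_l]}\varphi_i\big)_{1\leq i,l\leq r};
\end{equation*}
\item an abelian group $G$ of frequencies is always given the discrete topology, its compact dual $\widehat G$ carries the Haar probability measure, and $e_\xi$ is the character of $\widehat G$ defined by $\xi\in G$;
\item a \emph{trigonometric polynomial} is a finite sum $f=\sum a_\xi e_\xi$, and $\spec f=\{\xi:a_\xi\neq0\}$;
\item for a finite family of sets $\Omega_i\subseteq G$, $\Dec_u(\{\Omega_i\})$ is the least $D$ such that
\begin{equation*}
\Big\|\sum_if_i\Big\|_u\leq D\Big(\sum_i\|f_i\|_u^2\Big)^{1/2}
\end{equation*}
for all trigonometric polynomials with $\spec f_i\subseteq\Omega_i$;
\item $K=\F_Q((\pi))$ is a local field of characteristic $p$, with $\cO=\F_Q[[\pi]]$ and $|\pi|=Q^{-1}$;
\item $\cP_n$ is the set of cosets of $\pi^n\cO$ in $\cO$, called balls of \emph{level} $n$, and $\cP_n(I)$ consists of those inside $I$;
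\item $\langle X\rangle$ is the smallest coset of an additive subgroup containing $X$, and for $\varphi\in\cO[t]^r$ and $\theta\in\cP_n$ the \emph{cap} over $\theta$ is
\begin{equation*}
\cU_\theta^\varphi=\langle\varphi(\theta)\rangle+\pi^{j_rn}\cO^r\subseteq K^r.
\end{equation*}
\end{itemize}

Theorem \ref{mainthm} follows from a weighted estimate for general systems. This is the counterpart of \cite[Theorem 1.1]{Woo19}. The determinant $\cW_\varphi$ replaces the Wronskian, and $\kappa_r$ replaces $r(r+1)/2$.

\begin{theorem}\label{weighted}
Let $\varphi_1,\ldots,\varphi_r$ be polynomials with coefficients in $\F_q[T]$ such that $\cW_\varphi$ is not identically zero. Then, for all $\eps>0$, $N\in\N$ and complex numbers $a_x$,
\begin{equation*}
\Big\|\sum_{x\in\I_N}a_xe_{\varphi(x)}\Big\|_{2\kappa_r}\lesssim_{q,\varphi,\eps}q^{\eps N}\Big(\sum_{x\in\I_N}|a_x|^2\Big)^{1/2}.
\end{equation*}
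In particular, if $A\subseteq\I_N$ and $s\leq\kappa_r$, then the system $\sum_{i=1}^s\varphi(x_i)=\sum_{i=1}^s\varphi(y_i)$ has $O_{q,\varphi,\eps}(q^{\eps N}(\#A)^s)$ solutions in $A^{2s}$.
\end{theorem}

\begin{remark}
As soon as $r\geq p$, we have $\kappa_r>r(r+1)/2$. For example, by Lemma \ref{minors} the theorem applies in characteristic $2$ to the monomials with any $r$ consecutive odd exponents, and gives a bound of diagonal order for all $s\leq r^2$. Over $\Z$, passing $r(r+1)/2$ with $r$ equations calls for arguments adapted to the particular system; see \cite{Woo26} for a recent one.
\end{remark}

\begin{proof}[Proof of Theorem \ref{mainthm} from Theorem \ref{weighted}]
Let $r=k-\lfloor k/p\rfloor$, so that $\kappa=\kappa_r$. The system \eqref{system} is equivalent to $\sum\gamma_r(x_i)=\sum\gamma_r(y_i)$. Hence $J_{s,k}(N)=\|f\|_{2s}^{2s}$, where $f=\sum_{x\in\I_N}e_{\gamma_r(x)}$. The matrix defining $\cW_{\gamma_r}$ is unitriangular, so $\|f\|_{2\kappa}\lesssim_\eps q^{(1/2+\eps)N}$. For $s\leq\kappa$ we conclude by H\"older, and for $s>\kappa$ by $\|f\|_\infty\leq q^N$.
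\end{proof}

\begin{corollary}\label{hua}
If $p\nmid k$ and $s\geq\kappa$, then the equation $x_1^k+\cdots+x_s^k=y_1^k+\cdots+y_s^k$ has $O_{q,s,k,\eps}(q^{(2s-k+\eps)N})$ solutions in $\I_N^{2s}$.
\end{corollary}
\begin{proof}
The sums $\sum_i(x_i^j-y_i^j)$ with $j<k$ take at most $q^{(\kappa-k)N}$ joint values. By Cauchy--Schwarz, each value accounts for at most $J_{s,k}(N)$ solutions.
\end{proof}

Both theorems rest on the following decoupling inequality.

\begin{theorem}[Decoupling in characteristic $p$]\label{decthm}
Let $\varphi\in\cO[t]^r$, and let $n,\nu\geq0$ be integers. Let $\Theta$ be the set of $\theta\in\cP_n$ that contain a point $c$ with $|\cW_\varphi(c)|\geq Q^{-\nu}$. Then, for every $\eps>0$,
\begin{equation*}
\Dec_{2\kappa_r}\big(\{\cU^\varphi_\theta\}_{\theta\in\Theta}\big)\lesssim_{K,r,\eps}Q^{C_0\nu+\eps n},
\end{equation*}
where $C_0$ depends only on $p$ and $r$.
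\end{theorem}

Our starting point is the paper of Johnsrude--Lin \cite{JL} on restricted projections in $\Q_p^n$. For $p>n$, they carry the bilinear proof of decoupling due to Guo--Li--Yung--Zorin-Kranich \cite{GLYZ} over to $\Q_p^n$; see \cite{Li} for the parabola. Orthogonal projections are not available there. They instead slice along a linear subspace, follow the frequencies through the transposed map, and use the exact ultrametric uncertainty principle.

We observe that this mechanism needs only that the map be \emph{additive}. In characteristic $p$, the Frobenius map may therefore be used in changes of variable. It removes from a Taylor expansion the terms whose exponents are divisible by $p$, and the local model of a curve with $\cW_\varphi\neq0$ becomes $\gamma_r$. Two further facts are needed. A family of binomial minors, which stand in for the Vandermonde determinant, do not vanish modulo $p$. Also, the iteration of \cite{GLYZ} still closes when the degrees $1,\ldots,r$ are replaced by $j_1,\ldots,j_r$. That iteration descends from efficient congruencing \cite{Woo16,Woo19}. The comparison of a curve with its model follows Pramanik--Seeger \cite{PS}, and Wronskians formed from selected Hasse derivatives are familiar from St\"ohr--Voloch \cite{SV}. The proofs below use no result from these papers. We do not settle the conjecture for the sparser translation-invariant systems that are also treated in \cite{KLZ}.

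The paper proceeds by successive reductions. Section \ref{completion} deduces Theorem \ref{weighted} from Theorem \ref{decthm}. Section \ref{comparison} reduces Theorem \ref{decthm} to the case $\varphi=\gamma_r$, and Section \ref{model} proves that case by induction on $r$. The appendices contain the slicing lemma and the algebraic facts about curves.

\section{Passage to a completion}\label{completion}

To apply Theorem \ref{decthm} we need a place at which $\cW_\varphi(x)$ is not too small. A bounded number of places will serve for all $x$.

\begin{proof}[Proof of Theorem \ref{weighted} assuming Theorem \ref{decthm}]
The $O_\varphi(1)$ roots of $\cW_\varphi$ are handled by the triangle inequality. For every other $x\in\I_N$, the value $\cW_\varphi(x)$ is a nonzero element of $\F_q[T]$ of degree at most $C_\varphi N$. Fix $M\geq C_\varphi/\eps$ distinct monic irreducibles $\varpi_1,\ldots,\varpi_M$, with degrees $d_i$ and valuations $v_i$. Since $\sum_id_iv_i(\cW_\varphi(x))\leq C_\varphi N$, some $i$ satisfies
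\begin{equation}\label{goodplace}
d_iv_i(\cW_\varphi(x))\leq\eps N.
\end{equation}
As $M$ is independent of $N$, we may assume that \eqref{goodplace} holds with the same $i$ whenever $a_x\neq0$.

Let $K$ be the completion of $\F_q(T)$ at $\varpi_i$, so that $Q=q^{d_i}$ and $\F_q[T]\subseteq\cO$. By Lemma \ref{change}, we may regard the frequencies $\varphi(x)$ as elements of $K^r$. Put $n=\lceil N/d_i\rceil$ and $\nu=\lfloor\eps N/d_i\rfloor$. Distinct elements of $\I_N$ lie in distinct balls of level $n$, and if $a_x\neq0$ then the ball containing $x$ belongs to $\Theta$. Theorem \ref{decthm}, applied to the functions $a_xe_{\varphi(x)}$, gives the required inequality with constant
\begin{equation*}
O_{q,\varphi,\eps}(Q^{C_0\nu+\eps n})=O_{q,\varphi,\eps}(q^{(C_0+1)\eps N}).
\end{equation*}
This suffices, because $C_0$ does not depend on the place. The counting statement follows from H\"older and orthogonality.
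\end{proof}

\section{Decoupling for curves via the reduced moment curve}\label{comparison}

From now on $K$ is fixed, and implicit constants may depend on $K$ and $r$. Write
\begin{equation*}
\cD_r(n)=\Dec_{2\kappa_r}\big(\{\cU_\theta^{\gamma_r}\}_{\theta\in\cP_n}\big).
\end{equation*}
Given functions $f_\theta$ indexed by $\cP_n$ and a ball $I$ of level at most $n$, we put $f_I=\sum_{\theta\in\cP_n(I)}f_\theta$. If $\spec f_\theta\subseteq\cU_\theta^\varphi$ for all $\theta$, then
\begin{equation}\label{specI}
\spec f_I\subseteq\langle\varphi(I)\rangle+\pi^{j_rn}\cO^r.
\end{equation}

\begin{theorem}[Reduced moment curve]\label{modelthm}
For all $r\in\N$ and $\eps>0$, we have $\cD_r(n)\lesssim_\eps Q^{\eps n}$.
\end{theorem}

The next implication will be used inside the induction on $r$, so we state it for one dimension at a time.

\begin{proposition}\label{transfer}
If Theorem \ref{modelthm} holds for a given $r$, then Theorem \ref{decthm} holds for the same $r$.
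\end{proposition}

\begin{proof}
Let $\spec f_\theta\subseteq\cU_\theta^\varphi$, with $f_\theta=0$ for $\theta\notin\Theta$. For $0\leq a\leq n$, set
\begin{equation*}
S(a)=\Big(\sum_{I\in\cP_a}\|f_I\|_{2\kappa_r}^2\Big)^{1/2}.
\end{equation*}
We must bound $S(0)$ in terms of $S(n)$. The triangle inequality and Cauchy--Schwarz give
\begin{equation}\label{trivial}
S(a)\leq Q^{(a'-a)/2}S(a')\qquad(a\leq a'\leq n).
\end{equation}
Let $\mu=C_1\nu$, with $C_1$ as in Lemma \ref{normalform}. We claim that, for integers $\ell\geq0$,
\begin{equation}\label{step}
S(a)\leq\cD_r(\ell)S(a+\ell)\qquad\text{if }\ j_r\ell\leq a-\mu\ \text{ and }\ a+\ell\leq n-\mu.
\end{equation}

Fix $I\in\cP_a$ containing a member of $\Theta$, and choose $c\in I$ with $|\cW_\varphi(c)|\geq Q^{-\nu}$. Let $L_c$ be the map given by Lemma \ref{normalform}, and put $L=\operatorname{diag}(\pi^{-aj_1},\ldots,\pi^{-aj_r})\circ L_c$. For $t\in\cO$, that lemma gives
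\begin{equation*}
L\big(\varphi(c+\pi^at)-\varphi(c)\big)\in\gamma_r(t)+\pi^{a-\mu}\cO^r,\qquad L(\pi^{j_rn}\cO^r)\subseteq\pi^{j_r(n-a)-\mu}\cO^r.
\end{equation*}
Under the conditions in \eqref{step}, both subgroups on the right lie in $\pi^{j_r\ell}\cO^r$. For $I'\in\cP_{a+\ell}(I)$, write $\widetilde{I'}=\pi^{-a}(I'-c)\in\cP_\ell$. Since $L$ is additive and caps are cosets, \eqref{specI} yields
\begin{equation*}
L(\spec f_{I'})-L\varphi(c)\subseteq\cU^{\gamma_r}_{\widetilde{I'}}.
\end{equation*}
By Lemma \ref{slicing} with $g=1$, we have $\|f_I\|_{2\kappa_r}^2\leq\cD_r(\ell)^2\sum_{I'}\|f_{I'}\|_{2\kappa_r}^2$. Summing over $I$ proves \eqref{step}.

Put $a_0=2\mu+2j_r$. If $n\leq a_0+\mu$, then \eqref{trivial} alone suffices. Otherwise, define
\begin{equation*}
a_{i+1}=\min\big(a_i+\lfloor(a_i-\mu)/j_r\rfloor,\ n-\mu\big).
\end{equation*}
Here $\lfloor(a_i-\mu)/j_r\rfloor\geq a_i/(2j_r)$, so the sequence reaches $n-\mu$ in $O(\log n)$ steps. We use \eqref{trivial} from $0$ to $a_0$ and from $n-\mu$ to $n$, and \eqref{step} in between. If $\cD_r(\ell)\leq C_\eps Q^{\eps\ell}$ for all $\ell$, this gives
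\begin{equation*}
S(0)\leq Q^{(a_0+\mu)/2}\,C_\eps^{O(\log n)}\,Q^{\eps n}S(n)\lesssim_\eps Q^{2C_1\nu+2\eps n}S(n).\qedhere
\end{equation*}
\end{proof}

\section{Decoupling bound for the reduced moment curve}\label{model}

We prove Theorem \ref{modelthm} by induction on $r$. For $r=1$ the caps are the balls $\theta$ themselves and the exponent is $2$, so $\cD_1(n)=1$ by Parseval. Let $r\geq2$. By Proposition \ref{transfer}, we may assume Theorem \ref{decthm} in every dimension $d<r$. We abbreviate
\begin{equation*}
\gamma=\gamma_r,\qquad\cD=\cD_r,\qquad u_d=2\kappa_d,\qquad u=u_r.
\end{equation*}

\subsection{From linear to bilinear constants}

A \emph{family of level $n$} is a tuple $(f_\theta)_{\theta\in\cP_n}$ of trigonometric polynomials with $\spec f_\theta\subseteq\cU_\theta^\gamma$. For such a family, put $\Sigma(I)=\big(\sum_{\theta\in\cP_n(I)}\|f_\theta\|_u^2\big)^{1/2}$. By Lemmas \ref{rescaling} and \ref{change}, the part of a family lying over a ball $I$ of level $a$ can be rescaled to a family of level $n-a$, without changing the integral of any product of powers of absolute values. In particular,
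\begin{equation}\label{rescaled}
\|f_I\|_u\leq\cD(n-a)\Sigma(I).
\end{equation}

\begin{definition}
For $v\in[0,u]$ and $1\leq a,b\leq n$, let $\cB_n(v;a,b)$ be the least $B$ such that
\begin{equation*}
\int|f_I|^v|f_J|^{u-v}\leq B^u\,\Sigma(I)^v\Sigma(J)^{u-v}
\end{equation*}
for every family of level $n$ and all $I\in\cP_a$, $J\in\cP_b$ lying in different balls of level $1$.
\end{definition}

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $\cB_n(v;a,b)=\cB_n(u-v;b,a)$, and $\log\cB_n(v;a,b)$ is convex in $v$.
\item $1\leq\cB_n(v;a,b)\leq\cD(n-a)^{v/u}\cD(n-b)^{1-v/u}$.
\item If $v\geq2$ and $a\leq a'\leq n$, then $\cB_n(v;a,b)\leq Q^{(a'-a)/2}\cB_n(v;a',b)$.
\item $\cD(n)^2\leq1+Q\sum_{m=1}^n\cB_m(u/2;1,1)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition and H\"older. For the lower bound in (b), take $f_I$ and $f_J$ to be single characters; for the upper bound, use H\"older and \eqref{rescaled}.

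For (c), put $W=|f_J|^{u-v}$, and suppose that for some $D\geq1$
\begin{equation}\label{weighteddec}
\|f_I\|_{L^v(W)}\leq D\Big(\sum_{I'\in\cP_{a'}(I)}\|f_{I'}\|_{L^v(W)}^2\Big)^{1/2}.
\end{equation}
Each norm on the right is at most $\cB_n(v;a',b)^{u/v}\,\Sigma(I')\Sigma(J)^{(u-v)/v}$, and $\sum_{I'}\Sigma(I')^2=\Sigma(I)^2$. Thus, if \eqref{weighteddec} holds for all families and all admissible $I,J$, then
\begin{equation}\label{consequence}
\cB_n(v;a,b)\leq D^{v/u}\cB_n(v;a',b)\leq D\,\cB_n(v;a',b).
\end{equation}
The triangle inequality and Cauchy--Schwarz allow $D=Q^{(a'-a)/2}$.

For (d), sort the pairs of distinct balls in $\cP_n$ by the smallest ball $P$ containing both:
\begin{equation*}
|f_\cO|^2=\sum_{\theta\in\cP_n}|f_\theta|^2+\sum_{l=0}^{n-1}\sum_{P\in\cP_l}\ \sum_{\substack{I,J\in\cP_{l+1}(P)\\I\neq J}}f_I\overline{f_J}.
\end{equation*}
Rescaling $P$ gives $\|f_I\overline{f_J}\|_{u/2}\leq\cB_{n-l}(u/2;1,1)^2\Sigma(I)\Sigma(J)$, and $\sum_{I,J}\Sigma(I)\Sigma(J)\leq Q\Sigma(P)^2$. Now take $L^{u/2}$ norms in the identity.
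\end{proof}

\subsection{Descent in dimension}

For $1\leq d\leq r-1$, put
\begin{equation*}
\rho_d=\frac{j_{r-d+1}}{j_d}.
\end{equation*}
At the exponent $u_d$, the ball $I$ can be subdivided almost without loss down to $\rho_d$ times the level of $J$.

\begin{lemma}\label{descent}
Let $1\leq d\leq r-1$, $1\leq b\leq n$ and $1\leq a\leq a'\leq\min(n,\rho_db)$. Then
\begin{equation*}
\cB_n(u_d;a,b)\lesssim_\eps Q^{\eps n}\cB_n(u_d;a',b).
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{consequence}, it is enough to prove \eqref{weighteddec} with $v=u_d$ and $D\lesssim_\eps Q^{\eps n}$. Lemma \ref{rescaling}, applied at level $0$, lets us translate the parameter. We may thus assume that $J=\pi^b\cO$, and then $I$ consists of units.

Let $\Phi:K^r\to K^d$ be the projection to the last $d$ coordinates, and set
\begin{equation*}
\varphi(t)=\Phi\gamma(t)=(t^{j_{r-d+1}},\ldots,t^{j_r}),\qquad m=j_{r-d+1}b.
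\end{equation*}
Note that $j_da'\leq m\leq j_rn$. Let $\tau:K^d\to K^d$ delete, in the Laurent expansion of each coordinate, all terms $c_i\pi^i$ with $i\geq m$. This map is additive, its kernel is $\pi^m\cO^d$, and $\tau\xi-\xi\in\pi^m\cO^d$ for all $\xi$. Put $L=\tau\circ\Phi$.

Since $\varphi(J)\subseteq\pi^m\cO^d$, \eqref{specI} shows that $\spec f_J\subseteq\ker L$. For $I'\in\cP_{a'}(I)$, it shows that
\begin{equation*}
L(\spec f_{I'})\subseteq\langle\varphi(I')\rangle+\pi^m\cO^d\subseteq\cU_{I'}^\varphi.
\end{equation*}
Lemma \ref{slicing} with $g=f_J$ therefore gives \eqref{weighteddec} with $D=\Dec_{u_d}\big(\{\cU_{I'}^\varphi\}_{I'\in\cP_{a'}(I)}\big)$.

Finally, $\partial^{[l]}t^j=\binom jlt^{j-l}$, so that
\begin{equation*}
\cW_\varphi(t)=t^{\kappa_r-\kappa_{r-d}-\kappa_d}\det\left(\binom{j_{r-d+i}}{j_l}\right)_{1\leq i,l\leq d}.
\end{equation*}
By Lemma \ref{minors}, $|\cW_\varphi|=1$ on $I$. Theorem \ref{decthm} in dimension $d$, with $\nu=0$, gives $D\lesssim_\eps Q^{\eps a'}$.
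\end{proof}

\subsection{Closing the iteration}

\begin{proof}[Proof of Theorem \ref{modelthm}]
Since $1\leq\cD(n)\leq Q^{n/2}$, the exponent
\begin{equation*}
\eta=\limsup_{n\to\infty}\frac{\log_Q\cD(n)}{n}
\end{equation*}
lies in $[0,\frac12]$. We must show that $\eta=0$. For $\alpha,\beta\in(0,1)$, define
\begin{equation*}
E(v;\alpha,\beta)=\limsup_{n\to\infty}\frac{\log_Q\cB_n(v;\lceil\alpha n\rceil,\lceil\beta n\rceil)}{n}.
\end{equation*}
By Lemma \ref{basic}(a), $E$ is convex in $v$ and $E(v;\alpha,\beta)=E(u-v;\beta,\alpha)$. By part (b),
\begin{equation}\label{upper}
E(v;\alpha,\beta)\leq\eta,\qquad E(0;\alpha,\beta)\leq(1-\beta)\eta.
\end{equation}
Part (a) also gives $\cB_n(u/2;1,1)\leq\cB_n(v;1,1)$. Combining this with (d), and using (c) for each of the two balls, we get
\begin{equation}\label{lower}
\eta\leq E(v;\alpha,\beta)+\tfrac12(\alpha+\beta)\qquad(2\leq v\leq u-2).
\end{equation}

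For small $\beta>0$, put $A_0(\beta)=(1-\beta)\eta$ and
\begin{equation*}
A_d(\beta)=E(u_d;\rho_d\beta,\beta)\qquad(1\leq d\leq r-1).
\end{equation*}
We have
\begin{equation}\label{raise}
E(u_d;\alpha,\beta)\leq A_d(\beta)\qquad(1\leq d\leq r-1,\ \ \alpha\leq\rho_d\beta).
\end{equation}
Indeed, let $a=\lceil\alpha n\rceil$, $b=\lceil\beta n\rceil$ and $a'=\lceil\rho_d\beta n\rceil$, so that $a\leq a'<\rho_db+1$. If $a<a'$, then Lemma \ref{descent} takes us from $a$ to $a'-1$, and Lemma \ref{basic}(c) from $a'-1$ to $a'$.

For $1\leq d\leq r$, set
\begin{equation*}
\Delta_d=\kappa_r-\kappa_{r-d}-\kappa_{d-1},\qquad\vartheta_d=j_d/\Delta_d.
\end{equation*}
The sequence $(j_i)$ is increasing, so $\kappa_r-\kappa_{r-d}\geq\kappa_d$ and $0<\vartheta_d\leq1$. These weights are chosen so that
\begin{equation*}
u_d=\vartheta_d(u-u_{r-d})+(1-\vartheta_d)u_{d-1}.
\end{equation*}
For $1\leq d\leq r-1$, convexity and symmetry now give
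\begin{equation*}
A_d(\beta)\leq\vartheta_dE(u_{r-d};\beta,\rho_d\beta)+(1-\vartheta_d)E(u_{d-1};\rho_d\beta,\beta).
\end{equation*}
Since $\rho_d\rho_{r-d}=j_{d+1}j_{r-d+1}/(j_dj_{r-d})>1$, we may apply \eqref{raise} to the first term. To the second we apply \eqref{raise} if $d\geq2$, using $\rho_d<\rho_{d-1}$, and \eqref{upper} if $d=1$. Thus, for all small $\beta$,
\begin{equation}\label{recursion}
A_d(\beta)\leq\vartheta_dA_{r-d}(\rho_d\beta)+(1-\vartheta_d)A_{d-1}(\beta).
\end{equation}

Define
\begin{equation*}
\sigma_d=\liminf_{\beta\to0^+}\frac{\eta-A_d(\beta)}{\beta}\qquad(0\leq d\leq r-1).
\end{equation*}
Then $\sigma_0=\eta$. The other $\sigma_d$ are nonnegative by \eqref{upper} and finite by \eqref{lower}. From \eqref{recursion} and $\vartheta_d\rho_d=j_{r-d+1}/\Delta_d$, we obtain
\begin{equation*}
\sigma_d\geq\frac{j_{r-d+1}}{\Delta_d}\,\sigma_{r-d}+\Big(1-\frac{j_d}{\Delta_d}\Big)\sigma_{d-1}\qquad(1\leq d\leq r-1).
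\end{equation*}
Add these $r-1$ inequalities. For $1\leq i\leq r-1$, the coefficient of $\sigma_i$ on the right is
\begin{equation*}
\frac{j_{i+1}}{\Delta_{r-i}}+\Big(1-\frac{j_{i+1}}{\Delta_{i+1}}\Big).
\end{equation*}
(For $i=r-1$ the second term does not occur in the sum, but it vanishes because $\Delta_r=j_r$.) Since
\begin{equation*}
\Delta_{r-i}=\kappa_r-\kappa_i-\kappa_{r-i-1}=\Delta_{i+1},
\end{equation*}
this coefficient equals $1$. The coefficient of $\sigma_0$ is $1-j_1/\Delta_1=1-1/j_r>0$. Cancelling $\sigma_1+\cdots+\sigma_{r-1}$ leaves $0\geq(1-1/j_r)\eta$, and so $\eta=0$.
\end{proof}

By Proposition \ref{transfer}, this also completes the proof of Theorem \ref{decthm}.

\section{Appendix A: Decoupling lemmas for abelian groups}

Let $L:G\to H$ be a homomorphism of abelian groups, and let $L^*:\widehat H\to\widehat G$ be its dual, so that $e_\xi(L^*y)=e_{L\xi}(y)$. We write all groups additively.

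\begin{lemma}[Change of variables]\label{change}
Suppose that $L$ is injective, and let $\zeta\in H$. For $f=\sum a_\xi e_\xi$, put $\tilde f=\sum a_\xi e_{L\xi+\zeta}$. Then, for any trigonometric polynomials $f_1,\ldots,f_m$ and exponents $v_i\geq0$,
\begin{equation*}
\int_{\widehat H}\prod_i|\tilde f_i|^{v_i}=\int_{\widehat G}\prod_i|f_i|^{v_i}.
\end{equation*}
\end{lemma}
\begin{proof}
We have $|\tilde f|=|f\circ L^*|$. The map $L^*$ is a continuous surjective homomorphism of compact groups, so it carries Haar measure to Haar measure.
\end{proof}

The next lemma is the form that the Fourier slicing argument of \cite[Appendix B]{JL} takes for an arbitrary homomorphism.

\begin{lemma}[Slicing]\label{slicing}
Let $2\leq v<\infty$, $w\geq0$ and $\zeta\in H$. Let $f_i$ and $g$ be trigonometric polynomials on $\widehat G$ with
\begin{equation*}
L(\spec f_i)+\zeta\subseteq\Omega_i,\qquad\spec g\subseteq\ker L.
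\end{equation*}
Then, with $W=|g|^w$,
\begin{equation*}
\Big\|\sum_if_i\Big\|_{L^v(W)}\leq\Dec_v(\{\Omega_i\})\Big(\sum_i\|f_i\|_{L^v(W)}^2\Big)^{1/2}.
\end{equation*}
\end{lemma}
\begin{proof}
For $z\in\widehat G$, the function $f_i^z(y)=e_\zeta(y)f_i(z+L^*y)$ is a trigonometric polynomial on $\widehat H$ with spectrum in $\Omega_i$. Hence
\begin{equation*}
\Big\|\sum_if_i^z\Big\|_v^2\leq\Dec_v(\{\Omega_i\})^2\sum_i\|f_i^z\|_v^2.
\end{equation*}
Take $L^{v/2}(W)$ norms in $z$, and use the triangle inequality on the right. Since $W(z+L^*y)=W(z)$, translation invariance gives $\int\|f^z\|_v^v\,W(z)\,dz=\|f\|_{L^v(W)}^v$, both for $f=f_i$ and for $f=\sum_if_i$. The result follows.
\end{proof}

\section{Appendix B: Curves in characteristic \texorpdfstring{$p$}{p}}

For $\xi\in K^r$, let $\xi^{(m)}$ be the vector obtained by raising each coordinate to the power $p^m$. An \emph{additive polynomial map} is a finite sum $\xi\mapsto\sum_{m\geq0}M_m\xi^{(m)}$, where the $M_m$ are $r\times r$ matrices over $K$. Such maps are additive and closed under composition. If the coefficients lie in $\pi^{-\mu}\cO$, then the map sends $\pi^i\cO^r$ into $\pi^{i-\mu}\cO^r$ for every $i\geq0$. We will use that each $1\leq i\leq j_r$ is uniquely of the form $p^mj_l$ with $l\leq r$, and that $t^i$ is then the $l$-th coordinate of $\gamma_r(t)^{(m)}$.

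\begin{lemma}[Rescaling]\label{rescaling}
Let $c\in\cO$ and $0\leq a\leq n$. There is an additive bijection $L$ of $K^r$ such that $\xi\mapsto L(\xi-\gamma_r(c))$ sends $\cU^{\gamma_r}_\theta$ into $\cU^{\gamma_r}_{\pi^{-a}(\theta-c)}$ for every $\theta\in\cP_n(c+\pi^a\cO)$.
\end{lemma}
\begin{proof}
Expanding each $(t-c)^{j_l}$ by the binomial theorem, we may write
\begin{equation*}
\gamma_r(t-c)=\gamma_r(-c)+\Lambda\gamma_r(t),
\end{equation*}
where $\Lambda$ is an additive polynomial map with coefficients in $\cO$. The $l$-th coordinate of $\Lambda\xi$ is $\xi_l$ plus a function of $\xi_1,\ldots,\xi_{l-1}$, so $\Lambda$ is bijective. Setting $t=c$ gives $\gamma_r(-c)=-\Lambda\gamma_r(c)$. Therefore $L=\operatorname{diag}(\pi^{-aj_1},\ldots,\pi^{-aj_r})\circ\Lambda$ satisfies
\begin{equation*}
L\big(\gamma_r(t)-\gamma_r(c)\big)=\gamma_r\big(\pi^{-a}(t-c)\big),\qquad L(\pi^{j_rn}\cO^r)\subseteq\pi^{j_r(n-a)}\cO^r.\qedhere
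\end{equation*}
\end{proof}

\begin{lemma}[Normal form]\label{normalform}
There is an integer $C_1=C_1(p,r)$ with the following property. Let $\varphi\in\cO[t]^r$ and $c\in\cO$ satisfy $|\cW_\varphi(c)|\geq Q^{-\nu}$, and put $\mu=C_1\nu$. Then there is an additive polynomial map $L_c$, with coefficients in $\pi^{-\mu}\cO$, such that
\begin{equation*}
L_c\big(\varphi(c+h)-\varphi(c)\big)=\gamma_r(h)+h^{j_r+1}R(h),\qquad R\in\pi^{-\mu}\cO[h]^r.
\end{equation*}
\end{lemma}
\begin{proof}
Put $\psi(h)=\varphi(c+h)-\varphi(c)$, and fix the least $m_*$ with $p^{m_*}>j_r$. Congruences are taken modulo $h^{j_r+1}K[h]^r$, and additive polynomial maps respect them. Grouping the monomials of $\psi$ by the power of $p$ in their exponents, we have
\begin{equation*}
\psi(h)\equiv\sum_{0\leq m<m_*}M_m\gamma_r(h)^{(m)}
\end{equation*}
for matrices $M_m$ over $\cO$, with $M_0=(\partial^{[j_l]}\varphi_i(c))_{i,l}$. By Cramer's rule, $M_0^{-1}$ has entries in $\pi^{-\nu}\cO$. Define
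\begin{equation*}
Z\xi=-\sum_{1\leq m<m_*}M_0^{-1}M_m\xi^{(m)},\qquad L_c=(1+Z+\cdots+Z^{m_*-1})\circ M_0^{-1}.
\end{equation*}
Then $M_0^{-1}\psi\equiv(1-Z)\gamma_r$, and hence $L_c\psi\equiv\gamma_r-Z^{m_*}\gamma_r$. Each application of $Z$ multiplies the order of vanishing at $h=0$ by at least $p$, so $Z^{m_*}\gamma_r\equiv0$.

The map $L_c$ is a sum of compositions of at most $m_*$ maps, each of degree less than $p^{m_*}$ and with coefficients in $\pi^{-\nu}\cO$. Its coefficients therefore lie in $\pi^{-C_1\nu}\cO$ for some $C_1=C_1(p,r)$. As $\psi\in\cO[h]^r$, the same holds for the coefficients of $L_c\psi$, and so for those of $R$.
\end{proof}

It remains to prove the nonvanishing used in Lemma \ref{descent}. The idea is to count the zeros of a derivative. This count can fall short by one, and we then use that a derivative has no monomial with exponent congruent to $-1$ modulo $p$.

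\begin{lemma}[Binomial minors]\label{minors}
For $1\leq d\leq r$,
\begin{equation*}
\det\left(\binom{j_{r-d+i}}{j_l}\right)_{1\leq i,l\leq d}\not\equiv0\pmod p.
\end{equation*}
\end{lemma}
\begin{proof}
Suppose otherwise. Then there is a nonzero $P\in\F_p[t]$ in the span of $t^{j_{r-d+1}},\ldots,t^{j_r}$ such that the coefficients of $h^{j_1},\ldots,h^{j_d}$ in $P(1+h)$ all vanish. The exponents of $P$ are prime to $p$, so $P'\neq0$. Every monomial of $P(1+h)$ of degree less than $j_{d+1}$ has exponent divisible by $p$, and so has zero derivative. It follows that
\begin{equation}\label{divides}
t^A(t-1)^B\mid P',\qquad\text{where}\quad A=j_{r-d+1}-1,\quad B=j_{d+1}-1,
\end{equation}
while $\deg P'<j_{r+1}-1$.

If $i=(p-1)i_1+i_0$ with $0\leq i_0\leq p-2$, then $j_{i+1}-1=pi_1+i_0$. Write $r-d=(p-1)A_1+A_0$ and $d=(p-1)B_1+B_0$ in this form, so that $A=pA_1+A_0$ and $B=pB_1+B_0$.

If $A_0+B_0\leq p-2$, then $j_{r+1}-1=A+B$. Thus $\deg P'<A+B$, contrary to \eqref{divides}.

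Otherwise $p-1\leq A_0+B_0\leq2p-4$, and $j_{r+1}-1=A+B+1$. Now \eqref{divides} forces $P'$ to be a nonzero constant multiple of
\begin{equation*}
t^A(t-1)^B=t^{pA_1}(t^p-1)^{B_1}\cdot t^{A_0}(t-1)^{B_0}.
\end{equation*}
The first factor on the right is a nonzero polynomial in $t^p$. In the second, the only possible exponent congruent to $-1$ modulo $p$ is $p-1$. Its coefficient is $\pm\binom{B_0}{p-1-A_0}$, which is nonzero in $\F_p$ because $0\leq p-1-A_0\leq B_0<p$. So $P'$ contains a monomial whose exponent is congruent to $-1$ modulo $p$, and this is impossible.
\end{proof}

\end{document}
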